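# Which Calabi–Yau algebras come from quivers with potential?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Bergh proved that complete Calabi–Yau algebras come from quivers with potential, and Keller–Liu proved the relative version. We treat the global problem, with no completeness, grading or augmentation. In dimension at least 5, a connective dg algebra is the Ginzburg dg algebra of a finite quiver with polynomial potential if and only if it is finite, is exact Calabi–Yau, and a Witt class vanishes. In dimension 3 the same conditions characterise the étale quotients of Ginzburg dg algebras. We prove the relative version, apply the criterion to manifolds with circle actions, and exhibit an exact 3-Calabi–Yau algebra that has no potential.

## 1. Introduction

### Previous results

Ginzburg [Gi] expected the Calabi–Yau algebras arising in nature to come from potentials. He gave a partial result under additional hypotheses [Gi, Theorem 3.6.4], and conjectured that group algebras of aspherical 3-manifolds are examples.

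The expectation was confirmed for graded algebras by Bocklandt [Bo] and Segal [Se]. In characteristic zero, Van den Bergh [VdB] confirmed it for complete algebras, and Keller–Liu [KL] for morphisms of complete algebras. Tomonaga [To] obtains completed models for dg algebras with finite-dimensional $H_0$. These theorems are local. Van den Bergh wrote that "it is probably only sensible to attempt a classification in sufficiently local cases".

Davison [Da] showed that a potential forces the algebra to be *exact* Calabi–Yau, which rules out hyperbolic manifolds. He proposed circle bundles as a class where potentials should exist [Da, Conjecture 7.1.1]. Potentials were constructed for trivial circle bundles over surfaces [Da] and for finite-order mapping tori [Mi]. To my knowledge, no global criterion was known, nor whether exactness suffices.

### Results

Let $k$ be a field of characteristic $\ne2$ and let $l=\prod_i ke_i$ be a finite product of copies of $k$. Gradings are homological. Throughout, $A$ is a dg $l$-algebra concentrated in degrees $\ge0$, and $H=H_0(A)$ is finitely presented. A *free* $H$-bimodule is a finite sum of bimodules $He_i\otimes e_jH$.

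- $A$ is **finite** if $\bar P=H\otimes^{\mathbf L}_AH$ is quasi-isomorphic to a bounded complex of free bimodules. This implies that $A$ is smooth (Lemma 2.2).
- An **exact $n$-Calabi–Yau class** is a nondegenerate $\eta\in HH_n(A)$ in the image of Connes' map from $\overline{HC}_{n-1}(A)$. The bar denotes reduction modulo $l$, which does not affect the condition for odd $n$.
- Such a class makes $\bar P$ a Poincaré complex. Its **Witt class** $w(\eta)$ is its cobordism class, taken modulo constant forms when $n$ is even (§3).
- A morphism $\Gamma\to A$ is an **étale quotient** if it is surjective on $H_0$ and $A\otimes_\Gamma^{\mathbf L}A\to A$ is a quasi-isomorphism.

Our Ginzburg dg algebras (§2) have finite quivers and polynomial potentials, and are not completed.

**Theorem A.** *Let $\operatorname{char}k=0$, and let $n=3$ or $n\ge5$. The following are equivalent.*

1. *There is an $n$-dimensional Ginzburg dg algebra $\Gamma$ and a morphism of dg $l$-algebras $\Gamma\to A$ which is a quasi-isomorphism if $n\ge5$, and an étale quotient if $n=3$.*
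2. *$A$ is finite and has an exact $n$-Calabi–Yau class $\eta$ with $w(\eta)=0$.*

*The implication (2)$\Rightarrow$(1) holds in every characteristic $\neq2$.*

For an ordinary algebra $A$ and $n=3$, condition (1) makes $A$ the Jacobi algebra of a polynomial potential $W$, completed along $\ker(kQ\to A)$. Every representation scheme of $A$ is then a global critical locus of $\operatorname{tr}W$ (Proposition 6.1).

**Theorem B**, stated in §5, is the relative form of Theorem A. It globalises the theorem of Keller–Liu.

The Witt class vanishes in two natural situations.

**Theorem C.** *Let $\operatorname{char}k=0$.*

1. *Let $k$ be algebraically closed and $n\ge5$. If $A$ is smooth, has a left $n$-Calabi–Yau structure, and $\dim H<\infty$, then $A$ is Morita equivalent to an uncompleted Ginzburg dg algebra.*
2. *Let $M$ be a closed connected oriented $n$-manifold with an effective smooth circle action without fixed points. Suppose that the normal bundle of the fixed set of $-1\in S^1$ has a nowhere vanishing section. This holds for all principal circle bundles, and always when $n=3$. Then $C_*(\Omega M;k)$ satisfies condition (2) of Theorem A.*
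3. *For a closed orientable aspherical 3-manifold $M$, the algebra $k[\pi_1M]$ is an étale quotient of a 3-dimensional Ginzburg dg algebra if and only if $M$ admits an effective circle action.*

In particular, $k[\pi_1M]$ is quasi-isomorphic to a Ginzburg dg algebra for every closed oriented aspherical principal circle bundle of dimension $\ge5$.

Finally, exactness alone does not suffice, even if path algebras are replaced by arbitrary smooth algebras.

**Theorem D.** *Let $R=\mathbb C[x,y^{\pm1}]/(y^2-x^3-x-1)$, and let $n\geq 3$ be odd. Then $R^{\otimes n}$ is exact $n$-Calabi–Yau. It is not derived Morita equivalent to an étale quotient of an $n$-dimensional Ginzburg dg algebra, or of a deformed $n$-Calabi–Yau completion of a smooth dg algebra. Moreover, $R^{\otimes3}$ is not Morita equivalent to any Jacobi algebra $F/(\partial W)$ with $F$ finitely generated and quasi-free.*

**Limitations.** Dimension 4 is not covered. In dimension 3, I do not know whether "étale quotient" can be improved to "quasi-isomorphism".

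**Sources of ideas.** The calculus in §2 is a form of the extended de Rham complex of Ginzburg–Schedler [GS]. Integration by parts is borrowed from the commutative Darboux theorem of Brav–Bussi–Joyce [BBJ]. The finiteness and stabilisation arguments follow Wall [Wa] and Ranicki [Ra]. Witt-type obstructions to symmetric resolutions occur in commutative algebra in the work of Eisenbud–Popescu–Walter [EPW]. Theorem D uses a decomposition-of-the-diagonal argument in the style of Bloch–Srinivas.

## 2. Cell algebras and forms

A *cell algebra* is the path algebra of a finite quiver with arrows of degrees $\ge0$, equipped with a differential $d$.

**Lemma 2.1.** *Let $B\to A$ be a morphism of connective dg algebras inducing an isomorphism on $H_0$. Let $K$ be its cone, and let $N$ be the cone of $H\otimes_B^{\mathbf L}H\to H\otimes_A^{\mathbf L}H$. If $H_j(K)=0$ for $j<m$, then $H_j(N)=0$ for $j\le m$ and $H_{m+1}(N)\cong H_m(K)$. In particular, $B\to A$ is a quasi-isomorphism if and only if $N$ is acyclic.*

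*Proof.* The multiplication $A\otimes^{\mathbf L}_BA\to A$ has the section $a\mapsto1\otimes a$. Its cone is therefore $(K\otimes_B^{\mathbf L}A)[1]$ as a $B$–$A$-bimodule. Applying $H\otimes^{\mathbf L}_A-\otimes^{\mathbf L}_AH$ to the cone gives $N$. None of these tensor products changes the lowest homology. ∎

**Lemma 2.2.** *A finite $A$ is quasi-isomorphic to a cell algebra. This cell algebra can be obtained by adding arrows to any given cell algebra mapping to $A$.*

*Proof.* Add arrows of degrees 0 and 1 to get $B\to A$ inducing an isomorphism on $H_0$. Suppose the homology of $K$ vanishes below degree $m$. By Lemma 2.1, $H_m(K)$ is the lowest homology of a bounded free complex, so it is finitely generated. Kill it by adjoining finitely many arrows of degree $m$, and continue.

For large $m$, the complex $N$ has a bounded free model in degrees $\le m+1$, with homology only in degree $m+1$. That homology is stably free. Adjoining closed arrows of degree $m-1$ mapping to zero makes it free. Adjoining arrows of degree $m$ along a basis then makes $N$ acyclic. ∎

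### Forms

Let $A$ be a cell algebra. Enlarge its quiver by an arrow $Dv$ of degree $|v|+1$ parallel to each arrow $v$, and a loop $\theta_i$ of degree 0 at each vertex. Put $\theta=\sum\theta_i$. The enlarged path algebra has three derivations:

| | $v$ | $Dv$ | $\theta$ |
|---|---|---|---|
| $D$ | $Dv$ | $0$ | $0$ |
| $\delta$ | $dv$ | $-D(dv)+[\theta,v]$ | $0$ |
| $\iota$ | $0$ | $0$ | $1$ |

Checking on generators gives $D^2=\delta^2=0$ and $D\delta+\delta D=[\theta,-]$, and shows that $\iota$ commutes with $D$ and $\delta$.

Let $\Omega^p$ be the span, modulo graded commutators, of the words with exactly $p$ letters of the form $Dv$ or $\theta_i$. On these spaces $D$ and $\delta$ anticommute. Every element of $\Omega^1$ is uniquely of the form $\chi\theta+\sum_vc_vDv$, where each term is a combination of closed paths.

Before taking commutators, the words with one such letter form a dg bimodule $P$, and $\iota\colon P\to A$ is the standard bimodule resolution. Thus $\Omega^1=A\otimes_{A^e}P$, and $\Omega^2$ is the quotient of $P\otimes_{A^e}P$ by the swap.

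The complex $\bar P=H\otimes_AP\otimes_AH$ is free on the $\theta_i$ and the $Dv$. We write $\omega\mapsto\bar\omega$ for reduction of coefficients along $A\to H$. It kills every word containing an undifferentiated arrow of positive degree.

We use two standard facts ([CQ]; see [VdB, §7.2]).

- The mixed complex $(\Omega^1,\delta,D\iota)$ is quasi-isomorphic to the Hochschild mixed complex of $A$.
- In characteristic zero, $\iota$ identifies $\overline{HC}_*(A)$ with $H_*(\Omega^0/l)$, and Connes' map becomes $D$.

By the first fact, the first two components of a cyclic cycle representing an exact class $\eta$ give $\lambda\in\Omega^1$ of degree $n-1$ and $W\in\Omega^0$ of degree $n-3$ with
$$\delta\lambda=DW,\qquad \eta=[\iota D\lambda].\tag{1}$$
The form $\omega=D\lambda$ is a $\delta$-cycle. Its symmetrisation in $P\otimes_{A^e}P$ maps to $\iota\omega$ under $\iota\otimes1$, so it represents $\eta$.

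### Ginzburg dg algebras

Let $Q$ be a finite graded quiver with arrows in degrees $[0,n-2]$. Let $p_a,q_a$ be homogeneous linear combinations of arrows such that $\sum Dp_aDq_a$ is a nondegenerate form of degree $n$. Add loops $t_i$ of degree $n-1$, and put
$$t=\sum t_i,\qquad\lambda_\Gamma=t\theta+\sum p_aDq_a.$$
A cell algebra $\Gamma$ on this quiver is an *$n$-dimensional Ginzburg dg algebra* if
$$\delta\lambda_\Gamma=DW\quad\text{for some }W\in\Omega^0.\tag{2}$$
Setting $\Phi=W+\sum p_a\,dq_a$ and comparing coefficients, equation (2) becomes
$$dt=\sum(-1)^{|p_a|}[p_a,q_a],\qquad \sum(dp_a\,Dq_a+Dp_a\,dq_a)=D\Phi .$$
So $d$ is the Hamiltonian derivation of the potential $\Phi$. Up to sign conventions, these are the uncompleted deformed dg preprojective algebras of [VdB]. For $n=3$ the formulas read $dx^*=\partial W/\partial x$ and $dt=\sum[x,x^*]$.

## 3. The Witt class

In this section a *complex* is a bounded complex of free $H$-bimodules, and $\otimes$ means $\otimes_{H^e}$. Put $C^\dagger=\operatorname{Hom}_{H^e}(C,H^e)[n]$, and let $\operatorname{Sym}^2C$ be the quotient of $C\otimes C$ by the graded swap.

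An $n$-cycle $\omega\in\operatorname{Sym}^2C$ symmetrises to a chain map $\psi\colon C^\dagger\to C$. We call $(C,\omega)$ a *Poincaré complex* if $\psi$ is a homotopy equivalence. An *equivalence* of Poincaré complexes is a homotopy equivalence matching the homology classes of the forms.

A *Lagrangian* is a subcomplex $L\subset C$, with $L$ and $C/L$ free, satisfying two conditions:

- $\omega$ maps to zero in $\operatorname{Sym}^2(C/L)$;
- the induced map $L^\dagger\to C/L$ is a homotopy equivalence.

Cobordism classes of Poincaré complexes form a group $L_n(H^e)$. A Poincaré complex has class zero if and only if it is equivalent to one with a Lagrangian [Ra, §1].

For even $n$, a *constant form* is a nondegenerate form on an $l$-bimodule placed in degree $n/2$, extended to $H$. The *Witt class* is the class in $L_n(H^e)$, taken modulo constant forms if $n$ is even. We define $w(\eta)$ to be the Witt class of $(\bar P,\bar\omega)$. Since 2 is invertible, it depends only on the image of $\eta$ in $H_n(\bar P\otimes\bar P)$.

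Call $(S,\omega_S)$ *standard* if $\psi$ is an isomorphism and, for even $n$, the form on $S_{n/2}$ is constant in a chosen basis. For example, $E\oplus E^\dagger$ with its hyperbolic form is standard.

**Proposition 3.1.** *The Witt class of a Poincaré complex vanishes if and only if the complex is equivalent to a standard one.*

*Proof.* Let $S$ be standard. For odd $n$, the subcomplex $S_{<n/2}$ is Lagrangian. For even $n$, the subcomplex $S_{\le n/2}$, embedded diagonally in the middle degree, is Lagrangian in the sum of $S$ and the negative of its middle form. So the Witt class vanishes.

Conversely, suppose first that $(C,\omega)$ has a Lagrangian $L$. Lift $\omega$ to $T\in C\otimes L$. Then $\delta T$ lies in the kernel of $C\otimes L\to\operatorname{Sym}^2C$, so it is an antisymmetric element of $L\otimes L$.

Let $S=L\oplus L^\dagger$ as a graded bimodule, and let $c\in L^\dagger\otimes L$ be the canonical tensor. The equation $\delta c=\delta T$ extends the differential of $L$ uniquely to $S$. It squares to zero because $\delta^2c=\delta^2T=0$. The image of $c$ in $\operatorname{Sym}^2S$ is a cycle, and it makes $S$ standard.

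Define $h\colon S\to C$ by $h|_L=\mathrm{id}$ and $(h\otimes1)c=T$. This is a chain map preserving the forms. It is an equivalence because it induces the equivalence $L^\dagger\to C/L$ on quotients.

It remains to treat even $n$ when $C$ is cobordant to a constant form $C_0$. By the above, $C\oplus(-C_0)\oplus C_0$ is equivalent to a standard complex $S$. The form $(-C_0)\oplus C_0$ is hyperbolic, say $U\oplus U^\dagger$. Let $(h,g,g')\colon S\to C\oplus U\oplus U^\dagger$ be an equivalence. Since $U$ is concentrated in one degree, $g\psi g^\dagger=0$ and $g'\psi g^\dagger$ is an isomorphism. Moreover, $h\psi g^\dagger$ is null-homotopic.

Form $S'=U^\dagger[1]\oplus S\oplus U[-1]$ with additional differentials $\psi g^\dagger$ and $g$. It is standard for the sum of $\omega_S$ and the suitably signed hyperbolic form. The null-homotopy extends $h$ to a chain map $S'\to C$ vanishing on $U[-1]$. The additional differentials cancel the summands $U$ and $U^\dagger$, so this map is an equivalence. ∎

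An *elementary* complex consists of two copies of a free bimodule in adjacent degrees, joined by the identity.

**Lemma 3.2.** *Let $n\ge3$. Let $(C,\omega)$ have chosen bases and be equivalent to a standard complex. Then there are a sum $E$ of elementary complexes in degrees $\ge1$, a standard complex $S$, and a surjective equivalence $\pi\colon S\to C\oplus E$ such that:*

1. *$K=\ker\pi$ is a contractible direct summand concentrated in degrees $\le1$;*
2. *for even $n$, after ordering the bases, $\pi_{n/2}$ is a product of block unitriangular matrices.*

*Proof.* Let $h\colon S\to C$ be an equivalence with $S$ standard. The map $S\to C\oplus\operatorname{cone}(\mathrm{id}_S)$ is degreewise split injective, with contractible cokernel $E'=\operatorname{cone}(h)$. Hence
$$S\oplus E'\cong C\oplus\operatorname{cone}(\mathrm{id}_S).$$
The cycles of $E'$ are stably free. After adding elementary complexes to both sides, $E'$ is therefore a sum of elementary complexes. Add $E'^\dagger$ to both sides and give $E'\oplus E'^\dagger$ its hyperbolic form. Renaming, we obtain a chain isomorphism $g\colon S\to C\oplus E''$ which is an equivalence, with $S$ standard and $E''$ a sum of elementary complexes.

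Suppose $n=2r$. Let $T$ and $T'$ be the elementary complexes in degrees $r+1,r$ on $(C\oplus E'')_r$ and $S_r$ respectively. Add the standard complex $T\oplus T^\dagger$ to the source and $T'\oplus T^\dagger$ to the target. Extend $g$ by $-g_r^{-1}\colon T\to T'$ and by the identity of $T^\dagger$. Apart from an identity block, the matrix in degree $r$ becomes
$$\begin{pmatrix}0&-g_r^{-1}\\ g_r&0\end{pmatrix}=\begin{pmatrix}1&0\\ g_r&1\end{pmatrix}\begin{pmatrix}1&-g_r^{-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ g_r&1\end{pmatrix}.$$

For either parity, obtain $\pi$ by projecting away those added elementary summands of the target that have a term in degree $\le0$. ∎

## 4. Proof of Theorem A

### (1) implies (2)

The hypothesis gives $A\otimes_\Gamma P_\Gamma\otimes_\Gamma A\simeq A$. Hence $\bar P\simeq H\otimes_\Gamma P_\Gamma\otimes_\Gamma H$, and $A$ is finite. The form $D\lambda_\Gamma=Dt\,\theta+\sum Dp_aDq_a$ has constant coefficients and is nondegenerate. So the image $\eta$ of $[\iota D\lambda_\Gamma]=[Dt]$ is nondegenerate, and its Poincaré complex is standard. Finally, $dt$ is a sum of commutators, so $t$ defines a reduced cyclic class whose Connes image is $[Dt]$.

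### (2) implies (1)

By Lemma 2.2 we may assume that $A$ is a cell algebra. Choose $\lambda$ and $W$ as in (1). Two moves preserve (1):

- **Move I.** Replace $(\lambda,W)$ by $(\lambda+Dg,\,W-dg)$. This fixes $\omega$.
- **Move II.** Replace $\lambda$ by $\lambda-\delta\beta$. This adds $\delta D\beta$ to $\omega$.

Put $m=(n-2)/2$. Call an arrow *lower*, *middle* or *upper* according as its degree is less than, equal to or greater than $m$. Middle arrows occur only for even $n$.

**Step 1: stabilise.** Apply Proposition 3.1 and Lemma 3.2 to $\bar P$. Adjoining arrows $v,v'$ with $dv'=v$ does not change the quasi-isomorphism type of $A$. It adds to $\bar P$ an elementary complex in degrees $|v|+2,|v|+1$. We can therefore realise $E$, and assume that $\pi\colon S\to\bar P$.

For even $n$, lift the unitriangular factors of $\pi_{n/2}$ from $H^e$ to $A_0^e$. The lifts are still invertible. Since $m>0$, they define a change of the middle generators of $A$. After this change, $\pi_{n/2}$ takes the chosen basis of $S_{n/2}$ to the elements $Du$, with $u$ middle.

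**Step 2: arrange that $\bar\omega=\pi_*\omega_S$.** The difference is $\delta s$ for some $s\in\operatorname{Sym}^2\bar P$ of degree $n+1$. Write $s$ as a sum of words $a\,Dv\,b\,\xi$. Here $a,b\in H$, the letter $\xi$ is a basis element of $\bar P$, and $|Dv|\ge(n+1)/2$. In particular $|v|>0$.

Lift $a,b$ to $A_0$ and put $\beta=\sum avb\,\xi$. Then $\overline{D\beta}=s$, since all other terms of $D\beta$ contain $v$ undifferentiated. Move II gives the desired equality. The later steps do not change $\bar\omega$.

**Step 3: normalise the middle terms.** For odd $n$, put $\lambda_0=0$ and go to Step 4. Otherwise $n\ge6$, so $m\ge2$.

Write the constant middle component of $\bar\omega$ as $D\lambda_0$, where $\lambda_0=\sum p_aDq_a$ and $p_a,q_a$ are linear combinations of middle arrows. Let $\lambda_{\rm mid}$ be the sum of the terms of $\lambda$ of the form $aub\,Du'$, with $u,u'$ middle and $a,b\in A_0$. Let $D'$ be the derivation that applies $D$ to middle arrows only.

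The form $D'(\lambda_{\rm mid}-\lambda_0)$ reduces to zero along $A_0\to H$. By cyclic symmetry it is a sum of words $(d\rho)\,Du\,b\,Du'$ with $\rho\in A_1$. Apply Move II with $\beta=\sum\rho ub\,Du'$. Here $\overline{D\beta}=0$. Since $m\ge2$, the elements $\rho,du,du'$ involve only lower arrows. So the move subtracts exactly $\sum(d\rho)ub\,Du'$ from $\lambda_{\rm mid}$. (This is the step that fails for $n=4$.)

Now $D'(\lambda_{\rm mid}-\lambda_0)=0$. Let $\kappa$ be the derivation sending $Du\mapsto u$ for middle $u$ and killing the other letters. On the words in question, $D'\kappa+\kappa D'=2$. Hence $\lambda_{\rm mid}-\lambda_0=D'g$ for some $g$, and Move I arranges $\lambda_{\rm mid}=\lambda_0$.

**Step 4: integrate by parts.** Consider a term $c\,Dy$ of $\lambda-\lambda_0$ with $y$ middle or upper. Then $|c|=n-2-|y|\le m$. By Step 3 and this inequality, $c$ involves only lower arrows. Move I, with $g=\pm cy$, replaces the term by $\pm Dc\cdot y$. We arrive at
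$$\lambda=\chi\theta+\sum_{x\text{ lower}}p_x\,Dx+\lambda_0,\qquad \chi,p_x\in A.\tag{3}$$

**Step 5: construct $\Gamma$.** Let $C\subset A$ be the dg subalgebra generated by the lower and middle arrows. By (3), $DW=\delta\lambda$ contains no letter $Dy$ with $y$ upper. Since $|W|=n-3$, each word of $W$ contains at most one upper arrow. It follows that $W\in\Omega^0(C)$.

Form the graded algebra $\Gamma=C\langle x^*,t_i\rangle$, with an opposite arrow $x^*$ of degree $n-2-|x|$ for each lower $x$. Put
$$\lambda_\Gamma=t\theta+\sum x^*Dx+\lambda_0,$$
and define $f\colon\Gamma\to A$ by $f|_C=\mathrm{id}$, $f(x^*)=p_x$ and $f(t)=\chi$.

Regard $\delta\lambda_\Gamma=DW$ as an equation for an extension of $d$ from $C$ to $\Gamma$. The coefficients of $\theta$ and of the $Dx$ determine $dt$ and the $dx^*$ uniquely. For middle $u$, the coefficient of $Du$ involves only $\lambda_0$ and $W$. That part of the equation holds because it holds in $A$. Comparing the other coefficients with those of $\delta\lambda=DW$ shows that $fd=df$.

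The derivation $\delta^2$ vanishes on $C$, on $DC$ and on $\theta$. Therefore
$$(d^2t)\theta+\sum(d^2x^*)Dx=\delta^2\lambda_\Gamma=\delta DW.$$
The right side is computed in $C$, and it vanishes because it equals $\delta^2\lambda$ in $A$. Thus $d^2=0$, and $\Gamma$ is a Ginzburg dg algebra with $f(\lambda_\Gamma)=\lambda$.

**Step 6: compare $\Gamma$ and $A$.** The induced chain map $f_*\colon H\otimes_\Gamma P_\Gamma\otimes_\Gamma H\to\bar P$ is bijective in degrees $\le n/2$. Since it preserves the forms,
$$f_*\,\psi_\Gamma\,f_*^\dagger=\pi\,\psi_S\,\pi^\dagger .$$
In degrees $>n/2$, the maps $f_*^\dagger$, $\psi_\Gamma$, $\psi_S$ and $\pi$ are bijective. The map $\pi^\dagger$ is injective. Its cokernel $K^\dagger$ is concentrated in degrees $\ge n-1>n/2$. Hence $f_*$ is injective, with cokernel isomorphic to the contractible complex $K^\dagger$. So $f_*$ is a quasi-isomorphism.

The cone of $A\otimes^{\mathbf L}_\Gamma A\to A$ is bounded below and becomes acyclic after reduction to $H^e$. Considering its lowest homology shows that it is acyclic. All arrows of degree 0 of $A$ lie in $C$, so $f$ is an étale quotient.

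If $n\ge5$, then $\Gamma$ and $A$ have the same arrows of degrees 0 and 1. So $H_0(f)$ is bijective, and $f$ is a quasi-isomorphism by Lemma 2.1. ∎

## 5. The relative theorem

Let $\operatorname{char}k=0$. Declare some vertices *frozen*. Let $F$ be a cell algebra on those vertices, with arrows $y$ of degrees $\le(n-3)/2$. Let $B=F\langle y^*,z_i\rangle$ be an $(n-1)$-dimensional Ginzburg dg algebra containing $F$ as a dg subalgebra, with
$$\lambda_B=z\theta+\sum y^*Dy,\qquad\delta\lambda_B=DW_B.$$
Since $\delta\lambda_B$ contains no $Dy^*$, we have $W_B\in\Omega^0(F)$. The standard exact structure on $B$ is given by a cyclic cycle with first component $\lambda_B$.

Let $\Gamma$ be obtained from $F$ by adding the other vertices, loops $t_i$ at those vertices, and arrows carrying a nondegenerate form $\sum Dp_aDq_a$, with degrees as in §2. Define $\lambda_\Gamma$ as before. A *Ginzburg–Lazaroiu morphism* is a morphism $\gamma\colon B\to\Gamma$, equal to the identity on $F$, such that
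$$\delta\lambda_\Gamma=DW+\gamma(\lambda_B)$$
for some $W$. Comparing coefficients gives the formulas of [KL, §4.2], up to signs and without completion.

**Theorem B.** *Let $n=3$ or $n\ge5$, let $A$ be finite, and let $\varphi\colon B\to A$ respect the vertex idempotents. An exact relative $n$-Calabi–Yau structure on $\varphi$ extending the standard structure on $B$ makes*
$$N=\operatorname{cone}(H\otimes^{\mathbf L}_FH\to H\otimes^{\mathbf L}_AH)$$
*a Poincaré complex. There is such a structure with vanishing Witt class if and only if, up to quasi-isomorphism under $B$, the morphism $\varphi$ is a Ginzburg–Lazaroiu morphism ($n\ge5$), or such a morphism followed by an étale quotient ($n=3$).*

*Proof.* By Lemma 2.2, and since $B$ is cellular over $F$, we may assume that $A$ is a cell algebra containing the arrows of $F$, with $\varphi|_F=\mathrm{id}$. Then $N=\bar P/\bar P_F$, where $\bar P_F$ is spanned by the $Dy$ and the frozen $\theta_i$.

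A relative cyclic cycle gives $\delta\lambda=DW+\varphi(\lambda_B)$. For $\omega=D\lambda$, every word of $\delta\omega=-\varphi(D\lambda_B)$ has a letter in $\bar P_F$. So $\bar\omega$ gives a cycle in $\operatorname{Sym}^2N$.

Put $\bar P_B=H\otimes_BP_B\otimes_BH$. Nondegeneracy in the sense of [BD] is equivalent to the middle vertical map below being an equivalence:
$$\begin{array}{ccccc}
N^\dagger&\to&\bar P^\dagger&\to&\bar P_F^\dagger\\
\downarrow&&\downarrow&&\downarrow\\
\operatorname{cone}(\bar P_F\to\bar P)&\to&\operatorname{cone}(\bar P_B\to\bar P)&\to&(\bar P_B/\bar P_F)[1].
\end{array}$$
The right vertical map is an isomorphism, by the formula for $\lambda_B$. So nondegeneracy is equivalent to $N$ being Poincaré.

For a Ginzburg–Lazaroiu morphism, $N$ is standard and the pair $(t,z)$ gives the relative cyclic class. This proves "if".

For "only if", carry out Steps 1–4 with $N$ in place of $\bar P$. The arrows of $F$ are lower. We obtain (3), and $W\in\Omega^0(C)$ as before.

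Let $\tilde\Gamma$ be obtained from $B\sqcup_FC$ by adjoining a loop $t_i$ at every vertex and a dual arrow for every lower arrow. Write $\hat y$ for the new dual of a frozen arrow $y$. As in Step 5, the equation $\delta\lambda_{\tilde\Gamma}=DW+\lambda_B$ defines a differential on $\tilde\Gamma$, and we obtain a morphism $\tilde\Gamma\to A$ under $B$. The differential squares to zero because $\delta DW+DW_B$ is computed in $C$ and vanishes in $A$.

Let $\Gamma\subset\tilde\Gamma$ be generated by $C$, the non-frozen $x^*$ and the non-frozen $t_i$. It is stable under $d$. For frozen $y$ and $i$, the elements $d\hat y-y^*$ and $dt_i-z_i$ lie in $\Gamma\langle\hat y\rangle$. Hence $\tilde\Gamma$ is freely generated over $\Gamma$ by the $\hat y$, the frozen $t_i$, and their differentials.

The retraction $\tilde\Gamma\to\Gamma$ killing these generators is therefore a quasi-isomorphism. Its restriction to $B$ is a Ginzburg–Lazaroiu morphism. Step 6, applied modulo the common subcomplex $\bar P_F$, shows that $\Gamma\to A$ is an étale quotient, and a quasi-isomorphism for $n\ge5$. ∎

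## 6. Applications

### Étale quotients in dimension 3

**Proposition 6.1.** *Let $A$ be an ordinary algebra, and let $\Gamma=\Gamma(Q,W)\to A$ be an étale quotient of the 3-dimensional Ginzburg dg algebra of an ungraded quiver $Q$. Let $J$ be its kernel and $I=\ker(kQ\to A)$. Then:*

1. *$\Gamma/J^r\to A$ is a quasi-isomorphism for all $r\ge1$, and so is $\varprojlim\Gamma/J^r\to A$. In particular, $A=kQ/((\partial W)+I^r)$.*
2. *For each dimension vector $\mathbf v$, the scheme $\operatorname{Rep}_{\mathbf v}A$ is the critical locus of $\operatorname{tr}W$ on a $GL_{\mathbf v}$-invariant open subset of $\operatorname{Rep}_{\mathbf v}Q$.*

*Proof.* A graded ideal of a path algebra is, as a one-sided module, a sum of shifted vertex projectives. Filtering by the degrees of generators shows that each $J^r$ is a homotopically flat dg module.

Thus $J/J^2=J\otimes^{\mathbf L}_\Gamma A$ is the fibre of $A\to A\otimes^{\mathbf L}_\Gamma A$, and is acyclic. So is $J^r/J^{r+1}=J^{r-1}\otimes_\Gamma J/J^2$. This proves (1), using the Mittag-Leffler condition for the limit.

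Taking $r=2$ shows that $I/(\partial W)$ is an idempotent ideal. The ideal of $\operatorname{Rep}_{\mathbf v}A$ in the Noetherian scheme $\operatorname{Crit}(\operatorname{tr}W)$ is then idempotent, so this subscheme is open and closed. Remove its complement in the critical locus from $\operatorname{Rep}_{\mathbf v}Q$. ∎

### Proof of Theorem C(1)

After a Morita equivalence, $H$ is basic and $l=H/\operatorname{rad}H$. Every finitely generated projective $H^e$-module is then free in our sense. So smoothness implies finiteness.

By Goodwillie's theorem [Go], $A\to l$ induces an isomorphism on periodic cyclic homology. Hence every negative cyclic class of positive degree comes from reduced cyclic homology, and the Calabi–Yau class is exact.

On a minimal model of $\bar P$, the homotopy equivalence $\psi$ is an isomorphism. For even $n$, the middle form is constant modulo $\mathfrak r=\operatorname{rad}H^e$. Since 2 is invertible, a change of basis congruent to 1 modulo $\mathfrak r^j$ corrects an error in $\mathfrak r^j$ up to an error in $\mathfrak r^{2j}$. As $\mathfrak r$ is nilpotent, the minimal model is standard. Theorem A applies. ∎

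### Proof of Theorem C(2)

Put $G=\pi_1M$ and $A=C_*(\Omega M;k)$, so that $H=kG$. The complex $\bar P$ is the cellular chain complex of $M$ with local coefficients $kG\otimes kG$. Hence $A$ is finite.

*Exactness.* We have $HH_*(A)=H_*(LM)$, and Connes' sequence is the Gysin sequence for loop rotation [Go]. Let $o\colon M\to LM$ send a point to its orbit, and put $\eta=o_*[M]$. Stabilisers are finite, so $H_n^{S^1}(M;k)=H_n(M/S^1;k)=0$. Thus $[M]$ comes from $H^{S^1}_{n-1}(M;k)$. Since $o$ is equivariant, $\eta$ is exact.

*A decomposition of $M$.* Let $\tau$ be the action of $-1$. There is a smooth function $\phi$ with $\phi\tau=-\phi$ and with 0 as a regular value. Near the fixed set of $\tau$, take the fibrewise linear function dual to the given normal section. Extend it anti-invariantly, and perturb it where $\tau$ acts freely. Then $M=M_-\cup M_+$, where $M_-=\{\phi\le0\}$ and $M_+=\tau M_-$. Triangulate $M$ with $M_-$ as a subcomplex, and let $L\subset\bar P$ be the chains over $M_-$.

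*The Lagrangian.* The complex $\bar P\otimes_{H^e}\bar P$ is the cellular chain complex of a covering $Y\to M\times M$. A point of $Y$ is a pair $(x,y)$ together with homotopy classes of paths $x\to y$ and $y\to x$. The map $HH_*(A)\to H_*(Y)$ cuts a loop into its two halves. So the image of $\eta$ is represented by the map
$$M\to Y,\qquad x\mapsto(x,\tau x,\text{ the two half-orbits}).$$

This map intertwines $\tau$ with the swap. It lands in the subcomplex $Y'$ where $x\in M_-$ or $y\in M_-$. As $\tau$ preserves orientation, the resulting class in $H_n(Y')$ is swap-invariant. It therefore has a symmetric representative in $C_*(Y')=L\otimes\bar P+\bar P\otimes L$. This representative maps to zero in $\operatorname{Sym}^2(\bar P/L)$.

The induced map $L^\dagger\to\bar P/L$ is the composite, with local coefficients,
$$C^{n-*}(M_-)\xrightarrow{\ \tau^*\ }C^{n-*}(M_+)\xrightarrow{\ \cap[M_+,\partial M_+]\ }C_*(M_+,\partial M_+)\simeq C_*(M,M_-).$$
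It is an equivalence by Poincaré–Lefschetz duality. Its dual $(\bar P/L)^\dagger\to L$ is an equivalence too, so $\bar P^\dagger\to\bar P$ is an equivalence by the five lemma. Reduction to $H^e$ detects quasi-isomorphisms of bounded-below bimodules, so $\eta$ is nondegenerate. Moreover $L$ is a Lagrangian, so $w(\eta)=0$.

For a free action, $\tau$ has no fixed points. For $n=3$, its fixed set is a union of circles with orientable, hence trivial, normal bundles. So the hypothesis holds in both cases. ∎

### Proof of Theorem C(3)

An effective circle action on a closed aspherical manifold has no fixed points, by a theorem of Conner–Raymond (see [LR]). So one direction follows from part (2) and Theorem A.

Conversely, suppose $kG$ is an étale quotient of a Ginzburg dg algebra. It is then exact Calabi–Yau, so it has a non-scalar central unit [Da, §6]. This unit and its inverse are supported on the subgroup of elements with finitely many conjugates. That subgroup is torsion-free abelian, because $G$ is torsion-free. The unit is therefore a scalar multiple of a group element, and $G$ has nontrivial centre.

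By the Poincaré conjecture and the Seifert fibre space theorem [CJ, Ga], $M$ is Seifert fibred. A closed orientable aspherical Seifert manifold whose fundamental group has nontrivial centre admits an effective circle action [LR]. ∎

## 7. Exactness is not sufficient

### Proof of Theorem D

Let $E$ be the elliptic curve $y^2=x^3+x+1$. Then $X=\operatorname{Spec}R^{\otimes n}$ is open in $Y=E^n$. Put $A=R^{\otimes n}$. The form
$$dx_1\wedge\dots\wedge dx_n=d(x_1\,dx_2\wedge\dots\wedge dx_n)$$
vanishes nowhere on $X$. By the Hochschild–Kostant–Rosenberg theorem, it is an exact $n$-Calabi–Yau class.

Write $L^\vee$ for the derived bimodule dual. We claim that each description excluded in the theorem would give a perfect bimodule $L$ with
$$[A]=[L]-[L^\vee]\quad\text{in }K_0(A^e).\tag{4}$$
This property is preserved by étale quotients and by derived Morita equivalences. So it suffices to check three cases.

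- For a Ginzburg dg algebra, take the part of $P$ generated in degrees $<n/2$.
- For a deformed completion $\Pi$ of a smooth dg algebra $B$ [Ke], take $L=\Pi\otimes^{\mathbf L}_B\Pi$. There is a triangle $L^\vee[n-1]\to L\to\Pi$, and $n$ is odd.
- A Jacobi algebra $\Lambda=F/(\partial W)$ has a self-dual complex $P_3\to P_2\to P_1\to P_0$ of finitely generated projective bimodules, with $P_2\to P_1\to P_0\to\Lambda\to0$ exact [Gi, §5.1]. By self-duality, its homology in degrees 3 and 2 is $\operatorname{Ext}^i_{\Lambda^e}(\Lambda,\Lambda^e)$ for $i=0$ and $1$. These groups vanish if $\Lambda$ is 3-Calabi–Yau. The complex is then a resolution, and we take $L=(P_1\to P_0)$.

It remains to show that (4) is impossible. The $j$-invariant of $E$ is $6912/31$. It is not an algebraic integer, so $E$ has no complex multiplication. By Schneider's theorem, $E=\mathbb C/(\mathbb Z+\mathbb Z\zeta)$ with $\zeta$ transcendental. Let $\Theta=dz_1\wedge\dots\wedge dz_n$ on $Y$. For $\xi\in K_0(Y\times Y)$ put
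$$\nu(\xi)=\frac{\int_{Y\times Y}\operatorname{ch}_n(\xi)\wedge p_1^*\Theta\wedge p_2^*\bar\Theta}{\int_Y\Theta\wedge\bar\Theta}.$$
This is the scalar by which the correspondence $\operatorname{ch}_n(\xi)$ acts on the line $H^{n,0}(Y)$. In particular $\nu(\mathcal O_\Delta)=1$. We need three further properties.

*Integrality.* The Chern character on a torus is integral. So multiplication by $\nu(\xi)$ preserves the period group $\mathbb Z+\mathbb Z\zeta+\dots+\mathbb Z\zeta^n$ of $\Theta$. Apply this to $1$ and to $\zeta^n$. Since $\zeta$ is transcendental, we get $\nu(\xi)\in\mathbb Z$.

*Descent to $X\times X$.* Put $Z=Y\setminus X$. The restriction $K_0(Y\times Y)\to K_0(X\times X)$ is surjective. Its kernel is generated by sheaves supported on $Z\times Y$ or on $Y\times Z$. By Riemann–Roch, their classes $\operatorname{ch}_n$ are rational cycles with the same supports. One of $p_1^*\Theta$ and $p_2^*\bar\Theta$ vanishes on each such cycle, because $\dim Z<n$. So $\nu$ descends to $K_0(A^e)$.

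*Duality.* The bimodule dual is the usual dual followed by the swap of the factors. The dual multiplies $\operatorname{ch}_n$ by $(-1)^n=-1$. The swap replaces $\nu$ by its complex conjugate, which equals $\nu$. Hence $\nu(L^\vee)=-\nu(L)$.

Equation (4) would now give $1=2\nu(L)$ with $\nu(L)\in\mathbb Z$, a contradiction. ∎

### The Witt condition is independent

The following algebra is finite and exact, but has nonzero Witt class for every exact Calabi–Yau class. Take $k=l=\mathbb R$ and $A=\mathbb H\otimes\mathbb R[t]$, where $\mathbb H$ denotes the quaternions, $|t|=4$ and $d=0$.

The class $Dt$ is exact and nondegenerate, as one checks after complexification. So $A$ is exact 5-Calabi–Yau. The complex $\bar P=\mathbb H\oplus\mathbb H[5]$ has class zero in $K_0(\mathbb H^e)$, so $A$ is finite.

Every $\mathbb H$-bimodule has the form $\mathbb H\otimes V$ for a real vector space $V$. This identification respects $\operatorname{Sym}^2$, and the bimodule is free exactly when $4$ divides $\dim V$. A standard model of $\bar P$ would therefore give a strictly self-dual real complex $V$ with even-dimensional terms and with homology $\mathbb R$ in degrees 0 and 5.

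The equation $\delta\omega=0$ in $\operatorname{Sym}^2V_2$ makes the differential $V_3=V_2^*\to V_2$ skew-symmetric, so it has even rank. Then $\sum_{j\le2}\dim H_j(V)$ would be even, whereas it equals 1. By Proposition 3.1, the Witt class is nonzero.
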